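\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newcommand{\CC}{\mathbb{C}}\newcommand{\RR}{\mathbb{R}}
\newcommand{\cM}{\mathcal{M}}\newcommand{\cS}{\mathcal{S}}
\newcommand{\GL}{{\rm GL}}\newcommand{\rel}{{\rm rel}}
\newcommand{\rank}{{\rm rank}}\newcommand{\Res}{{\rm Res}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\begin{document}
\title{Invariant subvarieties of high rel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify primitive $\GL_2^+(\RR)$-orbit closures of rank at least two that have many isoperiodic deformations. In a stratum of genus $g$ with $n$ zeros, such an orbit closure is a component of the stratum as soon as its rel is at least $n-n^2/(400g)$.

If the orbit closure is saturated by the isoperiodic foliation, the same conclusion holds in every stratum with a simple zero and in every stratum with at least $20\sqrt g$ zeros. No lower bound on the rank in terms of the genus is needed.
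\end{abstract}
\maketitle

\section*{Introduction}

Let $\Omega M_g(m_1,\ldots,m_n)$ be the stratum of pairs $(X,\omega)$, where $X$ has genus $g$ and the holomorphic one-form $\omega$ has zeros of orders $m_i\geq1$. By \cite{EM18}, \cite{EMM15} and \cite{Fi16b}, the closure $\cM$ of a $\GL_2^+(\RR)$-orbit is algebraic and linear in period coordinates. Such closures are called \emph{invariant subvarieties}. The dimension of $\cM$ is $2\,\rank(\cM)+\rel(\cM)$, where $\rel(\cM)\leq n-1$ counts the deformations that fix all absolute periods.

In higher rank one expects almost nothing besides strata, quadratic doubles and their covers. Mirzakhani's conjecture says that there is nothing else in rank at least three. In rank two there are sporadic examples (\cite{EMMW20}, \cite{La26}, \cite{AJ26}). The classification is known if the rank is $g$ (\cite{MW18}) or at least $g/2+1$ (\cite{AW23}). In all ranks $\geq2$ it is known for hyperelliptic components (\cite{Ap18}) and, by recent work of Apisa and Jia, for principal strata (\cite{AJ26}).

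Here we assume that the rel, rather than the rank, is large. The extreme case $\rel(\cM)=n-1$ is that of \emph{saturated} subvarieties, the ones that are unions of isoperiodic leaves. They were classified in the principal stratum by Calsamiglia, Deroin and Francaviglia (\cite{CDF23}) and by Winsor (\cite{Wi24}). In other strata they obstruct the density of leaves, compare \cite{Wi26}. The best general restriction is Yang's inequality $\rank+\rel\leq g-1+\lfloor n/2\rfloor$ for subvarieties of rank less than $g$ (\cite{Ya26}). It imposes no condition when the rank is at most $g-\lceil n/2\rceil$.

Call $\cM$ \emph{primitive} if its generic surface is not a translation cover of degree greater than one. We prove:

\medskip\noindent
{\bf Corollary~\ref{highrel}.} \emph{A primitive invariant subvariety of rank at least two with $\rel\geq n-n^2/(400g)$ is a connected component of its stratum.}

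\medskip\noindent
{\bf Corollary~\ref{saturated}.} \emph{Let $m=\min m_i$. Suppose that $m=1$, or that $n\geq100(m+1)$, or that $n\geq20\sqrt g$. Then the primitive saturated subvarieties of rank at least two in $\Omega M_g(m_1,\ldots,m_n)$ are its connected components.}

\medskip
The proportion of partitions of $2g-2$ with a part equal to $1$ tends to one. The second statement therefore applies to asymptotically all strata.

Both results follow from a criterion that involves only a few of the zeros. Let $\kappa_z$ be the order of the zero $z$ plus one, and put $\kappa(Z)=\sum_{z\in Z}\kappa_z$. A zero is \emph{free} if moving it alone is an isoperiodic deformation within $\cM$.

\medskip\noindent
{\bf Theorem~\ref{main}.} \emph{Let $\cM$ be primitive of rank at least two, and suppose that one of the following holds.}
\begin{itemize}
\item[(i)] \emph{A set $Z$ of zeros supports $k\geq2$ independent rel deformations of $\cM$, and $6\kappa(Z)^2\leq kg$.}
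\item[(ii)] \emph{There are two free zeros $z_1,z_2$ with $24\kappa_{z_1}\kappa_{z_2}\leq g$.}
\item[(iii)] \emph{There is a free simple zero.}
\end{itemize}
\emph{Then $\cM$ is a component of a stratum or a quadratic double.}

\medskip
We do not prove Mirzakhani's conjecture in general. The classification of saturated subvarieties also remains open in strata with few zeros, none of them simple. That case includes every invariant subvariety of the minimal stratum. We have not optimized the constants.

The tangent space of $\cM$ splits the holomorphic one-forms into two summands. In Section~\ref{secder} we recall that they are orthogonal for a residue pairing at the moving zeros. This is a form of M\"oller's description of the tangent map in terms of multiplication of one-forms (\cite{Mo08}), and it also appears in \cite{Ya26}. It constrains only the first few Taylor coefficients of a form.

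The main step, in Section~\ref{secclass}, extends the constraint to all Taylor coefficients in flat coordinates, using two rel deformations at once. The outcome is a linear relation between the values of a one-form on different sheets at the zeros. The marked point theorem of Apisa and Wright (\cite{AW21}) excludes such a relation. Two preparations are needed. Section~\ref{secint} shows that rel flows have no holomorphic first integrals unless the Hodge structure on the tangent space is constant along them. Section~\ref{secfun} rules out functions of small degree with poles at the moving zeros.

\section{Invariant subvarieties and marked points}\label{secpre}

Throughout, $\cM$ is a primitive invariant subvariety of rank at least two, and $\Sigma$ is the set of zeros.

\medskip\noindent{\bf Normal coordinates.}
At each $z\in\Sigma$ there are $\kappa_z$ local coordinates $w$ with $\omega=d(w^{\kappa_z})$. We replace $\cM$ by a connected finite unramified cover of its normalization. We choose it so that the universal curve exists, the zeros are labelled, and one such coordinate is fixed at every zero. A meromorphic one-form has expansions
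$$\varphi=\sum_{i}a_{z,i}(\varphi)\,w^{i}\,\frac{dw}{w}.$$
The coefficient $a_{z,i}$ has \emph{weight} $\nu=i/\kappa_z$: replacing $\omega$ by $e^s\omega$ multiplies it by $e^{-\nu s}$. We write $U$ for a non-empty Zariski-open subset of $\cM$, which we shrink when necessary.

\medskip\noindent{\bf Parity.}
A generic surface of $\cM$ has a minimal half-translation quotient (\cite{AW21}). By primitivity the quotient map has degree one or two. In the second case the surfaces of $\cM$ carry an involution $\sigma$ with $\sigma^*\omega=-\omega$, and \emph{odd} means anti-invariant under $\sigma$. In the first case there is no $\sigma$, and the word \emph{odd} imposes no condition.

The tangent space $T$ of $\cM$ lies in the odd part of $H^1(X,\Sigma;\CC)$. We call $\cM$ \emph{full} if $T$ is the whole odd part. A full subvariety is a component of a stratum, or else a \emph{quadratic double}, i.e.\ the locus of holonomy double covers of a component of a stratum of quadratic differentials.

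\medskip\noindent{\bf Known results.}
Let $p$ be the projection to absolute cohomology and put $V=p(T)$. We use the following facts.
\begin{itemize}
\item[(F1)] The flat bundle $V$ is real, symplectic and compatible with the Hodge decomposition (\cite{AEM17}, \cite{Fi16a}). Hence so is its symplectic complement $W$ in the odd part of $H^1(X,\CC)$. The relative class of every form in $V^{1,0}$ lies in $T$ (\cite{Fi16b}, see also \cite{Ya26}).
\item[(F2)] The monodromy of $T$ is Zariski-dense in the connected group $G$ of automorphisms that are the identity on $T\cap\ker p$ and symplectic on $V$ (\cite{EFW18}).
\item[(F3)] The affine measure $\mu$ on the unit area locus of $\cM$ is finite (\cite{EM18}, \cite{EMM15}). By the Siegel--Veech formula (\cite{EM01}), the surfaces with a saddle connection shorter than $\varepsilon$ have measure $O(\varepsilon^2)$.
\item[(F4)] Let $\mathcal N$ be an orbit closure of surfaces with $N$ marked points that lies over $\cM$. If none of the points is periodic and no two are exchanged by $\sigma$, then $\dim\mathcal N=\dim\cM+N$ (\cite{AW21}). A point is \emph{periodic} if marking it alone does not increase the dimension of the orbit closure.
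\end{itemize}

We use (F4) in the following form. Let $z\in\Sigma$, and let $u$ be a complex number with $u^{\kappa_z}\in\RR\setminus\{0\}$. For small $s$, let $x_{z,u}(s)$ be the point near $z$ with coordinate $w=us^{1/\kappa_z}$. We use the same branch of $\log s$ at all zeros.

\begin{Lemma}\label{indep}
Let $x_1(s),\ldots,x_N(s)$ be distinct points of this form, no two of them exchanged by $\sigma$. Let $U^{(N)}$ be the space of surfaces in $U$ with $N$ distinct marked points outside $\Sigma$. If a closed analytic subset of $U^{(N)}$ contains $(X,\omega,x_1(s),\ldots,x_N(s))$ for an open set of $(X,\omega,s)$, then it is all of $U^{(N)}$.
\end{Lemma}

\begin{proof}
The point $x_{z,u}(s)$ is the end of a straight segment from $z$ with holonomy $u^{\kappa_z}s$. Extend the segments to all $s$ for which they avoid $\Sigma$ and have distinct endpoints. This gives a connected complex manifold $L$ of marked surfaces. Since the numbers $u^{\kappa_z}$ are real, the image of $L$ in the marked stratum is $\GL_2^+(\RR)$-invariant.

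There are only countably many invariant subvarieties (\cite{EMM15}). Hence the orbit closure of a very general point of $L$ contains a neighbourhood of that point in $L$. None of the marked points is periodic, because $s$ can be varied with $(X,\omega)$ fixed. By (F4) the closure of $L$ has non-empty interior. By analytic continuation, the given subset contains the part of $L$ over $U$, and the claim follows.
\end{proof}

\section{Derivatives along the isoperiodic foliation}\label{secder}

Let $\Lambda\subset\RR^\Sigma$ be the space of functions whose class in $\ker p\cong\CC^\Sigma/\CC$ lies in $T$. Its dimension is $\rel(\cM)+1$. For $Z\subset\Sigma$, let $\Lambda_Z$ be the subspace of functions supported on $Z$. These are the \emph{rel deformations supported on $Z$}. We put
$$\Delta_Z=\sum_{z\in Z}\kappa_z\,z.$$

Call a non-empty set $Z$ \emph{admissible} if all elements of $\Lambda_Z$ are odd and one of them has support exactly $Z$. For $\rho\in\Lambda$ the function $\rho+\rho\circ\sigma$ is constant. The first condition therefore holds whenever $2\kappa(Z)<\kappa(\Sigma)=2g-2+n$. The involution $\sigma$ has no fixed point in an admissible set.

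Each $\rho\in\Lambda$ is a holomorphic vector field on $\cM$. For small $t\in\CC$ its flow does not change the translation surface outside small discs around the zeros. Near $z$ the new normal coordinate satisfies
$$w_t^{\kappa_z}=w^{\kappa_z}-\rho(z)t.$$
Given a holomorphic family of meromorphic functions or one-forms with poles in $\Sigma$, we write $\delta_\rho$ for its $t$-derivative at a fixed point outside the discs. We write $\partial_\rho$ for the derivative of a function on $\cM$ along $\rho$. Differentiating the expansion in $w_t$ shows that $\delta_\rho\varphi$ is meromorphic on all of $X$, with
\begin{equation}\label{var}
a_{z,i}(\delta_\rho\varphi)=\partial_\rho\, a_{z,i}(\varphi)-\frac{i}{\kappa_z}\,\rho(z)\,a_{z,i+\kappa_z}(\varphi).
\end{equation}
The class of $\delta_\rho\varphi$ in $H^1(X\setminus\Sigma)$ is the Gauss--Manin derivative of the class of $\varphi$. If $\varphi$ is holomorphic at $z$, then $\delta_\rho\varphi$ has the same polar part at $z$ as $-\rho(z)\,d(\varphi/\omega)$. Likewise, for a function $h$, the sum $\delta_\rho h+\rho(z)\,dh/\omega$ has at $z$ at most the pole order of the family $h$.

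For forms that are holomorphic on the support of $\rho$ we put
$$q_\rho(\alpha,\beta)=\sum_{z}\rho(z)\,\Res_z\frac{\alpha\beta}{\omega}.$$
On holomorphic one-forms, $q_\rho$ is a constant multiple of the derivative of the period matrix along $\rho$.

\begin{Lemma}\label{orth}
Let $\varphi$ be a family of forms of the second kind with class in $V$. Suppose that $\varphi$ is holomorphic on the support of $\rho$, and that its polar coefficients at the other zeros are constant. Then $q_\rho(\varphi,\beta)=0$ for all $\beta\in W^{1,0}$.
\end{Lemma}

\begin{proof}
The class of $\delta_\rho\varphi$ lies in $V$, so its cup product with $\beta$ vanishes. Its only polar parts are those of $-\rho(z)\,d(\varphi/\omega)$. By the bilinear relations, the cup product is $\pm2\pi i\,q_\rho(\varphi,\beta)$.
\end{proof}

\begin{Lemma}\label{propag}
Let $\rho\in\Lambda$ be odd with $\rho(z)\neq0$. Let $\cS$ be a vector bundle over $U$ of meromorphic one-forms with poles in $\Sigma$, preserved by $\delta_\rho$. If $\varphi/\omega$ is regular at $z$ for all $\varphi\in\cS$, then $\cS\subset\CC\omega$.
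\end{Lemma}

\begin{proof}
The coefficients $a_{z,i}$ with $i<\kappa_z$ vanish on $\cS$. By \eqref{var} and induction, so do all $a_{z,i}$ with $\kappa_z\nmid i$. Hence every $\varphi/\omega$ takes the same value at $x_{z,1}(s)$ and at $x_{z,u}(s)$, where $u=e^{2\pi i/\kappa_z}$. These points are not exchanged by $\sigma$, since $\sigma z\neq z$. By Lemma~\ref{indep} every $\varphi/\omega$ is constant.
\end{proof}

This gives the criterion for fullness that we will verify.

\begin{Prop}\label{fullcrit}
Let $Z$ be admissible. Suppose that on the surfaces of $U$
\begin{itemize}
\item[(a)] there is no non-constant odd function in $H^0(X,\Delta_Z)$, and
\item[(b)] $\beta/\omega$ is regular on $Z$ for all $\beta\in W^{1,0}$.
\end{itemize}
Then $\cM$ is full.
\end{Prop}

\begin{proof}
Let $\rho\in\Lambda_Z$ have support $Z$. By (b), $\delta_\rho$ preserves $W^{1,0}$. Lemma~\ref{propag} gives $W^{1,0}\subset\CC\omega$, hence $W=0$.

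Let $\cS$ be the annihilator of $T$ in the odd part of $H^1(X\setminus\Sigma)$. By (F1), the flat bundle $\cS$ annihilates the relative classes of all holomorphic one-forms. It therefore consists of classes of forms with at most simple poles in $\Sigma$.

Let $\varphi$ be a flat local section of $\cS$. Then $\delta_\rho\varphi=dh$ for an odd function $h$, and \eqref{var} shows that $h\in H^0(X,\Delta_Z)$. By (a) we have $\delta_\rho\varphi=0$. Now \eqref{var}, for $-\kappa_z\leq i<0$, shows that $\varphi/\omega$ is regular on $Z$. Lemma~\ref{propag} gives $\cS\subset\CC\omega$. Since $\omega$ pairs non-trivially with $\bar\omega\in T$, we conclude that $\cS=0$.
\end{proof}

\section{First integrals of rel flows}\label{secint}

The next proposition uses the subharmonicity of the Hodge norm, as in \cite{Fo02} and \cite{Fi16a}. We apply it along rel leaves instead of Teichm\"uller discs. For the ergodicity of rel flows on whole strata, see \cite{CW24}.

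\begin{Prop}\label{nointegral}
Let $\rho\in\Lambda$, and suppose that $q_\rho$ does not vanish identically on the bundle $V^{1,0}$. Then every holomorphic function $\Phi$ on $U$ with $\partial_\rho\Phi=0$ is constant.
\end{Prop}

\begin{proof}
Suppose that $\Phi$ is not constant. By a leaf we mean a leaf of the holomorphic vector field $\rho$.

\emph{Step 1: there is a measurable inner product on $V_\RR$ that is parallel along the leaves.}
Put $R=T\cap\ker p$, and let $\mathfrak g=\mathfrak{sp}(V)\ltimes{\rm Hom}(V,R)$ be the Lie algebra of $G$. In period coordinates, consider the vector fields $v\mapsto\xi v+\lambda$ with $\xi\in\mathfrak g$ and $\lambda\in R$. They form the Lie algebra $\mathfrak g\oplus R$, in which $R$ is central. Let $\mathfrak a$ be the subalgebra of those that annihilate $\Phi$.

By analytic continuation, $\mathfrak a$ is invariant under monodromy. By (F2) its image in $\mathfrak g$ is an ideal. Suppose that this ideal acts non-trivially on $V$. Then it equals $\mathfrak g$, so $\mathfrak a\supset[\mathfrak a,\mathfrak a]=\mathfrak g$. Since $\mathfrak g\omega=T$, the function $\Phi$ would be constant. Hence the linear parts of $\mathfrak a$ act trivially on $V$.

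Attach to $(X,\omega)\in U$ the pair consisting of $p(\omega)$ and the Taylor series of $v\mapsto\Phi(\omega+v)$. This pair is parallel along the leaves. If $\xi$ lies in the Lie algebra of its stabilizer in $G(\RR)$, then $v\mapsto\xi v-\xi\omega$ belongs to $\mathfrak a$. The stabilizer is real algebraic, so it acts on $V$ through a finite group.

Truncate the Taylor series at the least order that gives the same stabilizer. Orbits of real algebraic groups are locally closed, so we can choose a representative of each orbit in a Borel way. For each representative, average a fixed inner product over the finite group, and transport the result along the orbit. This gives the required inner product. It extends by flatness across the isolated points where a leaf leaves $U$.

\emph{Step 2: the Hodge structure on $V$ is constant along the leaves.}
Let $t$ be the flow parameter, and let $v$ be a flat section of $V_\RR$. In a suitable real symplectic basis, its squared Hodge norm is $H_v=a^{\top}({\rm Im}\,\tau)^{-1}a$. Here $a$ is a constant real vector and $\tau$ is the period matrix of $V$. We may assume that $\tau=iI$ at a given point. With $B=\partial_t\tau/2i$ we have at this point
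$$\partial_tH_v=-a^{\top}Ba,\qquad \partial_t\bar\partial_tH_v=2|Ba|^2 .$$
Thus $H_v\,\partial_t\bar\partial_tH_v\geq2|\partial_tH_v|^2$.

Let $H$ be the sum of the $H_v$ over an orthonormal basis for the inner product of Step~1. By Cauchy--Schwarz, $H$ satisfies the same inequality. Hence $f=\log H$ satisfies
$$\partial_t\bar\partial_tf\geq|\partial_tf|^2.$$
The function $f$ is measurable and smooth along the leaves, and these derivatives are locally bounded on $\cM$.

The flow preserves area, and $\mu$ is locally a product with Lebesgue measure on the leaves. We may therefore integrate by parts along the leaves. For a compactly supported Lipschitz function $\chi$, this and Cauchy--Schwarz give
$$\int\chi^2|\partial_tf|^2\,d\mu\leq4\int|\partial_t\chi|^2\,d\mu.$$
Let $\ell$ be the length of the shortest saddle connection. Take $\chi=0$ where $\ell\leq\varepsilon^2$, take $\chi=1$ where $\ell\geq\varepsilon$, and let $\chi$ be affine in $\log\ell$ in between. The function $\ell$ is uniformly Lipschitz along the leaves. By (F3), the right hand side is $O(1/|\log\varepsilon|)$.

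Letting $\varepsilon\to0$, we find that $H$ is constant on almost every leaf. Then $\partial_t\bar\partial_tH=0$, so $B=0$. This contradicts the hypothesis on $q_\rho$.
\end{proof}

\section{Functions with poles at the moving zeros}\label{secfun}

In this section we verify condition (a) of Proposition~\ref{fullcrit}. Let $Z$ be admissible, and write $\Delta=\Delta_Z$ and $\kappa=\kappa(Z)$. We assume throughout the section that (a) fails:
\begin{equation}\label{hyp}
\text{for every surface in $U$ there is a non-constant odd function in $H^0(X,\Delta)$.}
\end{equation}
We will deduce an upper bound for the genus.

\begin{Lemma}\label{genus}
Let $B\geq2\Delta$ be a divisor of degree $b$ supported on $Z$. If $h^0(X,B)\geq k+2$ on $U$ for some $k\geq1$, then $g<3b^2/(2k)$.
\end{Lemma}

\begin{proof}
Let $K_j\subset\CC(X)$ be the field generated by $A_j=H^0(X,B+j\Delta)$. Fix $\rho\in\Lambda_Z$ with support $Z$. Then $\delta_\rho A_j\subset A_{j+1}$.

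We claim that $K_j=K_{j+1}$ implies $K_j=\CC(X)$. Otherwise $K_j$ defines a family of maps $\pi:X\to C$ of degree at least two. Let $h$ be a function as in \eqref{hyp}, and let $z$ be one of its poles. The fibre of $\pi$ through $z$ consists of poles of $h$, so it lies in $Z$. Hence $X\times_CX$ has a branch other than the diagonal through a point $(z,z')$, where $z'\in Z$ may equal $z$.

Follow this branch along the flow of $\rho$, starting from a generic surface. It sweeps out a surface germ $\Gamma$ in the space of triples $(x,x',t)$. This germ is a component of the locus given by the equations $F(x)=F(x')$ for $F\in A_j$. Since $\delta_\rho F\in K_j$, the vector field $\delta_\rho$, acting on both points, is tangent to $\Gamma$.

Consider the functions $\zeta=w_t^{\kappa_z}+\rho(z)t$ near $z$ and $\zeta'=w_t^{\kappa_{z'}}+\rho(z')t$ near $z'$. Both are annihilated by $\delta_\rho$. The image of $\Gamma$ under the finite map $(\zeta,\zeta',t)$ is therefore the product of an irreducible plane curve germ with the $t$-axis. This image contains the points $(\rho(z)t,\rho(z')t,t)$. Thus the curve is the line $\rho(z')\zeta=\rho(z)\zeta'$.

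Consequently the branch consists of pairs $(x_{z,u}(s),x_{z',u'}(s))$. The condition $\pi(x)=\pi(x')$ defines a proper analytic subset of $U^{(2)}$. By Lemma~\ref{indep}, the two points are exchanged by $\sigma$. Then $h$ is $\sigma$-invariant, which is impossible. This proves the claim.

Let $g_j$ be the genus of $K_j$, and put $e_j=[\CC(X):K_j]$ and $e=e_0$. The space $A_0$ maps the curve of $K_0$ birationally onto a non-degenerate curve of degree at most $b/e$, in a projective space of dimension at least $k+1$. Hence $e\leq b/k$, and Castelnuovo's bound (\cite{ACGH85}, III.2) gives
$$g_0\leq\frac{b^2}{2ke^2}.$$

By the claim, $d_j=e_j/e_{j+1}\geq2$ as long as $e_j>1$. A generic element of $A_{j+1}$ generates $K_{j+1}$ over $K_j$. Its degree on $X$ is at most $(j+3)b/2\leq\frac32\,2^jb$. The Castelnuovo--Severi inequality (\cite{St09}, Theorem~3.11.3) yields
$$e_{j+1}g_{j+1}\leq e_jg_j+\tfrac32\,b\,2^j(d_j-1).$$
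Moreover $\sum_j2^j(d_j-1)\leq\sum_jd_0\cdots d_{j-1}(d_j-1)=e-1$. Therefore
$$g\leq\frac{b^2}{2ke}+\frac32\,b\,(e-1).$$
The right hand side is convex in $e$. It is less than $3b^2/(2k)$ both at $e=1$ and at $e=b/k$.
\end{proof}

\begin{Prop}\label{nofun}
Under the assumption \eqref{hyp} the following hold.
\begin{itemize}
\item[(i)] If $k=\dim\Lambda_Z$, then $kg<6\kappa^2$.
\item[(ii)] If $Z$ consists of two free zeros $z_1,z_2$, then $g<24\kappa_{z_1}\kappa_{z_2}$.
\end{itemize}
\end{Prop}

\begin{proof}
Let $A$ be the bundle over $U$ with fibres $H^0(X,\Delta)$. Let $Z^0$ be the set of $z\in Z$ at which $dh/\omega$ is regular for all $h\in A$. If a non-zero $\rho\in\Lambda_Z$ were supported on $Z^0$, then $\delta_\rho$ would preserve $A$. Lemma~\ref{propag} would give $dA\subset\CC\omega$, hence $dA=0$, contrary to \eqref{hyp}. So there is no such $\rho$.

Let $h$ be a generic local section of $A$. At each $z\in Z\setminus Z^0$, the pole order of $dh/\omega$ is larger than that of any element of $A$. It follows that $\delta_\rho h\notin A$ for all non-zero $\rho\in\Lambda_Z\otimes\CC$. Thus $h^0(X,2\Delta)\geq k+2$, and Lemma~\ref{genus} with $B=2\Delta$ proves (i).

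For (ii), write $\kappa_i=\kappa_{z_i}$ and suppose that $\kappa_1\leq\kappa_2$. Let $\rho$ be the indicator function of $z_1$. Put $a=\lfloor2\kappa/\kappa_1\rfloor$ and $B=2\Delta+a\kappa_1z_1$. The functions $1,h,\delta_\rho h,\ldots,\delta_\rho^{a+1}h$ lie in $H^0(X,B)$. They are independent, because $z_1\notin Z^0$ and each application of $\delta_\rho$ increases the pole order at $z_1$. We apply Lemma~\ref{genus} with $b\leq4\kappa$ and $k=a+1>2\kappa/\kappa_1$. It gives $g<12\kappa\kappa_1\leq24\kappa_1\kappa_2$.
\end{proof}

\section{Two rel deformations}\label{secclass}

We now show that condition (b) of Proposition~\ref{fullcrit} follows from (a), provided that $Z$ supports two rel deformations.

\begin{Thm}\label{crit}
Let $Z$ be admissible with $\dim\Lambda_Z\geq2$. If the generic surface of $\cM$ has no non-constant odd function in $H^0(X,\Delta_Z)$, then $\cM$ is full.
\end{Thm}

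\begin{proof}
The \emph{jet} of a form is the collection of its coefficients $a_{z,i}$ with $z\in Z$ and $0<i<\kappa_z$. Let $J$ be the space of odd jets. In normal coordinates it does not depend on the surface. Let $E$ and $F$ be the images of $V^{1,0}$ and $W^{1,0}$ in $J$. By Proposition~\ref{fullcrit} it suffices to show that $F=0$.

\emph{Step 1: splitting the jets.}
By Serre duality, the hypothesis implies that $E+F=J$. Fix $\rho\in\Lambda_Z$ with support $Z$. The pairing $q_\rho$ is non-degenerate on $J$, and $E\perp F$ by Lemma~\ref{orth}. Hence $J=E\oplus F$ and $E=F^\perp$.

Choose $\rho'\in\Lambda_Z$ independent of $\rho$. For $e\in E$ we have $q_\rho((\rho'/\rho)e,F)=q_{\rho'}(e,F)=0$. So multiplication by $\rho'/\rho$ preserves $E$, and $E$ is the direct sum of its parts on the level sets of $\rho'/\rho$.

Let $Z_1$ be one of these level sets and put $Z_2=Z\setminus Z_1$. After subtracting a multiple of $\rho$, we may assume that $\rho'$ has support $Z_2$. Write $J=J_1\oplus J_2$ and $E=E_1\oplus E_2$ accordingly. We will prove that $E_1=J_1$. Since $Z_1$ is an arbitrary level set, this gives $F=0$.

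We have $E_2\neq0$. Otherwise $\delta_{\rho'}$ preserves $V^{1,0}$, and Lemma~\ref{propag} shows that $\cM$ has rank one. On the part of $E_2$ over each level set, $q_{\rho'}$ is a non-zero multiple of the non-degenerate form $q_\rho$. Hence Proposition~\ref{nointegral} applies to $\rho'$.

\emph{Step 2: the space $E_1$ is constant and graded.}
Let $e$ be a local section of $E_1$. Choose a section $\alpha$ of $V^{1,0}$ with jet $(e,0)$. Then $\delta_{\rho'}\alpha$ is holomorphic, so it lies in $V^{1,0}$. By \eqref{var}, its jet on $Z_1$ is $\partial_{\rho'}e$. Thus $E_1\subset J_1$ is constant along the flow of $\rho'$. Applying Proposition~\ref{nointegral} to ratios of Pl\"ucker coordinates, we see that $E_1$ is constant on $U$.

In particular, $E_1$ is invariant under rescaling $\omega$. It is therefore the direct sum of subspaces $E^\nu\subset J^\nu$, where $J^\nu$ is the part of $J_1$ of weight $\nu\in(0,1)$.

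\emph{Step 3: all Taylor coefficients.}
Write $a^\lambda(\varphi)$ for the vector of coefficients of weight $\lambda$ of $\varphi$ on $Z_1$. It is indexed by the $z\in Z_1$ for which $\lambda\kappa_z$ is an integer, and $\rho$ acts on it coordinatewise. Fix $\nu\in(0,1)$. We claim that for all $j\geq0$
\begin{equation}\label{allorders}
\rho^{\,j}a^{\nu+j}(\alpha)\in E^\nu\qquad\text{for all }\alpha\in V^{1,0}.
\end{equation}
For $j=0$ this is Step~2. Suppose that it holds for $j$.

Let $e\in E^{\nu'}$ for some $\nu'\in(0,1)$, and regard $e$ as a polynomial one-form near $Z_1$. Let $\varphi_e$ be a form of the second kind with class in $V$ that is holomorphic outside $Z_1$ and has the polar part of $-\rho\,d(e/\omega)$. Such a form exists: take $\delta_\rho\alpha$, where $\alpha\in V^{1,0}$ has jet $(e,0)$. It is unique modulo $V^{1,0}$. By the induction hypothesis,
$$\Phi=\rho^{\,j}a^{\nu+j}(\varphi_e)\bmod E^\nu$$
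is a well-defined holomorphic function on $U$.

We show that $\Phi=0$. By Lemma~\ref{orth}, the jet of $\varphi_e$ on $Z_2$ is $q_{\rho'}$-orthogonal to $F$. It therefore lies in $E_2$. After subtracting a section of $V^{1,0}$, we may assume that this jet is zero. Then $\delta_{\rho'}\varphi_e\in V^{1,0}$, so \eqref{var} and the induction hypothesis give $\partial_{\rho'}\Phi=0$. By Proposition~\ref{nointegral}, $\Phi$ is constant. On the other hand, replacing $\omega$ by $e^s\omega$ multiplies $\Phi$ by $\exp((\nu'-1-\nu-j)s)$. Since $\nu'-1-\nu-j<0$, we obtain $\Phi=0$.

Now let $\alpha$ be any local section of $V^{1,0}$, with jet $(e_1,e_2)$. Choose a section $\alpha'$ of $V^{1,0}$ whose jet on $Z_2$ is $(\rho/\rho')e_2$. The form $\delta_\rho\alpha-\delta_{\rho'}\alpha'$ has poles only on $Z_1$. Modulo $V^{1,0}$ it is the sum of the forms $\varphi_e$ over the homogeneous components $e$ of $e_1$. The forms $\varphi_e$ satisfy the inclusion in \eqref{allorders}, as we have just seen. So does $\delta_{\rho'}\alpha'$, by \eqref{var} and the induction hypothesis. Hence
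$$\rho^{\,j}a^{\nu+j}(\delta_\rho\alpha)=\partial_\rho\big(\rho^{\,j}a^{\nu+j}(\alpha)\big)-(\nu+j)\,\rho^{\,j+1}a^{\nu+j+1}(\alpha)$$
lies in $E^\nu$. The first term on the right lies in $E^\nu$ as well. This proves \eqref{allorders} for $j+1$.

\emph{Step 4: a relation between sheets.}
Let $c=(c_z)$ be a linear functional that vanishes on $E^\nu$. For a form $\alpha$ holomorphic near $Z_1$, summing its expansion over the sheets gives
\begin{equation}\label{relation}
\sum_zc_z\sum_{u^{\kappa_z}=\rho(z)}u^{(1-\nu)\kappa_z}\,\frac{\alpha}{\omega}\big(x_{z,u}(s)\big)=\sum_{j\geq0}c\big(\rho^{\,j}a^{\nu+j}(\alpha)\big)\,s^{\nu+j-1}.
\end{equation}
If $\sigma$ exists, it permutes the points $x_{z,u}(s)$ freely, because $\rho$ is odd. Choose one point $x_1(s),\ldots,x_N(s)$ from each orbit, or take all the points if there is no $\sigma$. For odd $\alpha$, the left hand side of \eqref{relation} has the form $\sum_lb_l\,(\alpha/\omega)(x_l(s))$ with constants $b_l$.

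By \eqref{allorders}, this sum vanishes for all $\alpha\in V^{1,0}$. By Lemma~\ref{indep}, it still vanishes when the $x_l(s)$ are replaced by arbitrary points of $X\setminus\Sigma$. Since the rank is at least two, some $\alpha/\omega$ is non-constant. Hence all $b_l$ are zero.

Thus \eqref{relation} vanishes for every odd form defined near $Z_1$, and $c$ vanishes on $J^\nu$. We conclude that $E^\nu=J^\nu$ for all $\nu$.
\end{proof}

\section{The classification}

\begin{Thm}\label{main}
Let $\cM$ be a primitive invariant subvariety of rank at least two, and suppose that one of the following holds.
\begin{itemize}
\item[(i)] There is a set $Z\subset\Sigma$ with $k=\dim\Lambda_Z\geq2$ and $6\kappa(Z)^2\leq kg$.
\item[(ii)] There are two free zeros $z_1,z_2$ with $24\kappa_{z_1}\kappa_{z_2}\leq g$.
\item[(iii)] There is a free simple zero.
\end{itemize}
Then $\cM$ is a component of a stratum or a quadratic double.
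\end{Thm}

\begin{proof}
In case (i), replace $Z$ by the support of a generic element of $\Lambda_Z$. Since $k\leq\kappa(Z)/2$, the hypothesis gives $\kappa(Z)\leq g/12$. In case (ii), take $Z=\{z_1,z_2\}$. In both cases $2\kappa(Z)<\kappa(\Sigma)$, so $Z$ is admissible. Proposition~\ref{nofun} shows that \eqref{hyp} fails, and Theorem~\ref{crit} applies.

In case (iii), let $z$ be the free simple zero and let $\rho$ be its indicator function. Suppose first that $\sigma$ exists. Since $\rho+\rho\circ\sigma$ is constant, we have $\Sigma=\{z,\sigma z\}$. Then $\cM=\Omega M_2(1,1)$ for dimension reasons.

If there is no $\sigma$, the generic surface is not hyperelliptic. So $h^0(X,2z)=1$, which is condition (a) of Proposition~\ref{fullcrit} for $Z=\{z\}$. If all forms in $V^{1,0}$ vanished at $z$, then $\delta_\rho$ would preserve $V^{1,0}$, contradicting Lemma~\ref{propag}. By Lemma~\ref{orth}, all forms in $W^{1,0}$ therefore vanish at $z$. This is condition (b).
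\end{proof}

\begin{Cor}\label{highrel}
A primitive invariant subvariety of rank at least two in $\Omega M_g(m_1,\ldots,m_n)$ with $\rel\geq n-n^2/(400g)$ is a connected component of the stratum.
\end{Cor}

\begin{proof}
Put $l=n-\rel(\cM)$. Then $1\leq l\leq n^2/(400g)<n/2$, and $\Lambda$ has codimension $l-1$ in $\RR^\Sigma$. Let $Z$ consist of $2l$ zeros of smallest order. We have $k=\dim\Lambda_Z\geq l+1$. Since $\kappa(\Sigma)<4g$, we also have $\kappa(Z)\leq8lg/n$. Hence
$$6\kappa(Z)^2\leq\frac{384\,l^2g^2}{n^2}\leq lg\leq kg,$$
and Theorem~\ref{main}~(i) applies. A quadratic double has rel at most $n/2$, so that case does not occur.
\end{proof}

\begin{Cor}\label{saturated}
Let $m=\min m_i$. Suppose that $m=1$, or that $n\geq100(m+1)$, or that $n\geq20\sqrt g$. Then the primitive saturated subvarieties of rank at least two in $\Omega M_g(m_1,\ldots,m_n)$ are its connected components.
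\end{Cor}

\begin{proof}
In a saturated subvariety all zeros are free. If $m=1$, the claim is contained in the proof of Theorem~\ref{main}~(iii).

Since $m+1<4g/n$, the third condition implies the second. So suppose that $n\geq100(m+1)$, and let $z_1,z_2$ be two zeros of smallest order. Then $\kappa_{z_1}=m+1$ and $\kappa_{z_2}<4g/(n-1)$. Hence
$$24\kappa_{z_1}\kappa_{z_2}<\frac{96(m+1)}{n-1}\,g\leq g,$$
and Theorem~\ref{main}~(ii) applies. As $n>2$, a saturated subvariety is not a quadratic double.
\end{proof}

\begin{thebibliography}{EMMW20}
\bibitem[Ap18]{Ap18} P.~Apisa, \emph{$\GL_2\RR$ orbit closures in hyperelliptic components of strata}, Duke Math.\ J.\ 167 (2018).
\bibitem[AJ26]{AJ26} P.~Apisa, L.~Jia, \emph{Contractive orbit closures and the classification of totally geodesic submanifolds of Teichm\"uller space}, arXiv:2612.29359.
\bibitem[AW21]{AW21} P.~Apisa, A.~Wright, \emph{Marked points on translation surfaces}, Geom.\ Topol.\ 25 (2021).
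\bibitem[AW23]{AW23} P.~Apisa, A.~Wright, \emph{High rank invariant subvarieties}, Ann.\ of Math.\ 198 (2023).
\bibitem[ACGH85]{ACGH85} E.~Arbarello, M.~Cornalba, P.~Griffiths, J.~Harris, \emph{Geometry of algebraic curves I}, Springer (1985).
\bibitem[AEM17]{AEM17} A.~Avila, A.~Eskin, M.~M\"oller, \emph{Symplectic and isometric ${\rm SL}(2,\RR)$-invariant subbundles of the Hodge bundle}, J.\ reine angew.\ Math.\ 732 (2017).
\bibitem[CDF23]{CDF23} G.~Calsamiglia, B.~Deroin, S.~Francaviglia, \emph{A transfer principle: from periods to isoperiodic foliations}, Geom.\ Funct.\ Anal.\ 33 (2023).
\bibitem[CW24]{CW24} J.~Chaika, B.~Weiss, \emph{On the ergodic theory of the real Rel foliation}, Forum Math.\ Pi 12 (2024).
\bibitem[EFW18]{EFW18} A.~Eskin, S.~Filip, A.~Wright, \emph{The algebraic hull of the Kontsevich--Zorich cocycle}, Ann.\ of Math.\ 188 (2018).
\bibitem[EM01]{EM01} A.~Eskin, H.~Masur, \emph{Asymptotic formulas on flat surfaces}, Ergodic Theory Dynam.\ Systems 21 (2001).
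\bibitem[EMMW20]{EMMW20} A.~Eskin, C.~McMullen, R.~Mukamel, A.~Wright, \emph{Billiards, quadrilaterals and moduli spaces}, J.\ Amer.\ Math.\ Soc.\ 33 (2020).
\bibitem[EM18]{EM18} A.~Eskin, M.~Mirzakhani, \emph{Invariant and stationary measures for the ${\rm SL}(2,\RR)$ action on moduli space}, Publ.\ Math.\ IH\'ES 127 (2018).
\bibitem[EMM15]{EMM15} A.~Eskin, M.~Mirzakhani, A.~Mohammadi, \emph{Isolation, equidistribution, and orbit closures for the ${\rm SL}(2,\RR)$ action on moduli space}, Ann.\ of Math.\ 182 (2015).
\bibitem[Fi16a]{Fi16a} S.~Filip, \emph{Semisimplicity and rigidity of the Kontsevich--Zorich cocycle}, Invent.\ Math.\ 205 (2016).
\bibitem[Fi16b]{Fi16b} S.~Filip, \emph{Splitting mixed Hodge structures over affine invariant manifolds}, Ann.\ of Math.\ 183 (2016).
\bibitem[Fo02]{Fo02} G.~Forni, \emph{Deviation of ergodic averages for area-preserving flows on surfaces of higher genus}, Ann.\ of Math.\ 155 (2002).
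\bibitem[La26]{La26} Y.~H.~J.~Lam, \emph{Invariant subvarieties, reflection groups, and non-abelian Hodge theory}, arXiv:2612.23333.
\bibitem[MW18]{MW18} M.~Mirzakhani, A.~Wright, \emph{Full-rank affine invariant submanifolds}, Duke Math.\ J.\ 167 (2018).
\bibitem[M\"o08]{Mo08} M.~M\"oller, \emph{Linear manifolds in the moduli space of one-forms}, Duke Math.\ J.\ 144 (2008).
\bibitem[St09]{St09} H.~Stichtenoth, \emph{Algebraic function fields and codes}, 2nd ed., Springer (2009).
\bibitem[Wi24]{Wi24} K.~Winsor, \emph{Saturated orbit closures in the Hodge bundle}, Int.\ Math.\ Res.\ Not.\ (2024).
\bibitem[Wi26]{Wi26} K.~Winsor, \emph{Isoperiodic forms and invariant subvarieties of connected strata}, arXiv:2606.01587.
\bibitem[Ya26]{Ya26} R.~Yang, \emph{Rank and rel in strata of Abelian differentials}, arXiv:2611.25118.
\end{thebibliography}
\end{document}
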